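\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\title[Log-concavity]{Vector partition functions and log-concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a finite list of vectors in a lattice. We prove that, if $X$ is unimodular, its vector partition function is log-concave along every line, and that it stays so when the vectors carry arbitrary log-concave weights. The weighted statement characterizes unimodular lists.

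In particular the number of contingency tables is log-concave along every line in the space of margins, which settles the two-point case of a question of Barvinok. The same holds for integer flows in any network, for the Kostant partition function of type $A$, and for the index multiplicities of the Atiyah--Singer symbols of a torus representation without non-trivial finite stabilizers.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a finite list of vectors in a lattice $\Gamma$, spanning a pointed cone. The \emph{vector partition function} $\PP_X(b)$ counts the ways of writing $b$ as a sum of vectors of $X$. If $\Gamma$ is the character group of a torus $G$, and $M_X$ is the representation with weights $X$, it is the multiplicity of $b$ in the symmetric algebra $S(M_X)$.

De Concini, Procesi and Vergne \cite{DPV} showed that these functions, taken for the various choices of signs in $X$, generate all index multiplicities of transversally elliptic operators on $M_X$. Following Dahmen and Micchelli \cite{DM}, they described them by difference equations, which are the discrete counterpart of the differential equations satisfied by splines.

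Splines also satisfy an inequality. The spline attached to $X$ is the volume of the polytope whose integral points are counted by $\PP_X(b)$, and it is log-concave by the Brunn--Minkowski theorem. Okounkov \cite{Ok} asked when multiplicities themselves are log-concave, and not only their classical limits. This fails for Littlewood--Richardson coefficients \cite{CDW}. For partition functions the most studied instance is the number $T(r;c)$ of \emph{contingency tables}, that is of matrices of non-negative integers with row sums $r$ and column sums $c$. Barvinok \cite{Ba} asked whether $T$ is log-concave, and raised the same question for integer flows and for the Kostant partition function.

In this paper we determine the lists for which the Brunn--Minkowski inequality holds for integral points, with no error term.

The case $\Gamma=\Z$ shows what to expect. If $X$ consists of $k+1$ copies of $1$, then $\PP_X(n)=\binom{n+k}{k}$ is log-concave. If $X=[1,2]$, the values are $1,1,2,2,\ldots$, and they are not. In the second example the circle has a point with stabilizer $\pm1$.

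We use the following definitions.
\begin{itemize}
\item The list $X$ is \emph{unimodular} if each linearly independent sublist is part of a basis of $\Gamma$.
\item A function $\phi:\Gamma\to\mathbb R_{\ge0}$ is \emph{log-concave} if $\phi(\beta)\ge\phi(b)^{1-t}\phi(b')^{t}$ whenever $0<t<1$ and the three points $b$, $b'$ and $\beta=(1-t)b+tb'$ lie in $\Gamma$.
\item A \emph{system of weights} is a family of log-concave functions $f_a$ on $\Z$, indexed by $a\in X$. Its partition function is
\[
\PP_X(b)=\sum_{x\in\Z^X,\ \sum x_aa=b}\ \prod_{a\in X}f_a(x_a),
\]
and we only consider weights for which these sums are finite.
\end{itemize}
The ordinary partition function corresponds to the characteristic function of $\Z_{\ge0}$. Other weights impose bounds on the $x_a$, or select a sublist. Our main result is the following.

\begin{theorem}\label{main}
For a finite list $X$ in $\Gamma$ the following are equivalent.
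\begin{enumerate}
\item $X$ is unimodular.
\item $\PP_X$ is log-concave for every system of weights.
\item The ordinary partition function of every sublist spanning a pointed cone is log-concave.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{tables}
If the margins $(r;c)$ and $(r';c')$ have an integral average, then
\[
T(r;c)\,T(r';c')\le T\Big(\frac{r+r'}2;\frac{c+c'}2\Big)^2 .
\]
The same is true for $0$--$1$ matrices, for matrices with arbitrary bounds on the entries, and for integer flows in any network with capacities.
\end{corollary}

The proof goes through a sharper inequality, which also covers midpoints that are not integral.

\begin{theorem}\label{sharp}
Let $\delta\in\Gamma$ be a vector, possibly zero, such that the list $[X,\delta]$ is unimodular. For every system of weights, and all $b,b',\beta\in\Gamma$ with $b+b'=2\beta+\delta$, we have
\begin{equation}\label{ineq}
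\PP_X(b)\,\PP_X(b')\le\PP_X(\beta+\delta)\,\PP_X(\beta).
\end{equation}
If each $f_a(x_a)$ is multiplied by $z_a^{x_a}$, where the $z_a$ are indeterminates, the inequality holds coefficient by coefficient.
\end{theorem}

Taking for weights the characteristic functions of intervals, one finds that the central section of a box contains the largest number of integral points (Lemma \ref{box}).

Let us recall what was known. Barvinok \cite{Ba} proved log-concavity for $p\times q$ tables of total sum $N$ up to a factor $N^{O(p+q)}$. The theory of Lorentzian polynomials gives better factors, and it gives exact log-concavity in the special directions $\epsilon_i-\epsilon_j$. This is due to Huh, Matherne, M\'esz\'aros and St.~Dizier \cite{HMMS} for the Kostant partition function, and follows from the work of Br\"and\'en, Leake and Pak \cite{BLP} for tables. Flows with all capacities equal to $1$ are orientations, for which one has the device of pairing the edges at each vertex (cf.\ \cite{Sc,BC}). For cographic lists one counts height functions, and log-concavity follows from the discrete Pr\'ekopa--Leindler inequality of Halikias, Klartag and Slomka \cite{HKS}; see also \cite{Sp}. To our knowledge, the exact inequality in an arbitrary direction was open for tables, for flows and for the Kostant partition function.

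Barvinok's question also allows convex combinations of more than two margins. On a lattice this does not follow formally from the two-point case, and we do not settle it. In \S\ref{limits} we show that the natural extension of our induction is false.

A few words on the method. Given integral points $x,y$ lying over $b,b'$, one wants to round their midpoint to two integral points lying over $\beta+\delta$ and $\beta$. An inequality on $\Z$ due to Klartag and Lehec \cite{KL}, extended in \cite{HKS}, does the counting, provided the rounding is decided one coordinate at a time. For flows no fixed order of the coordinates works. The main point is that the next coordinate may be chosen \emph{after} seeing the previous ones, so that we can follow the rounding error as it walks along the graph. This proves Corollary \ref{tables} in \S\ref{graphs}.

We pass to all unimodular lists through Seymour's decomposition of regular matroids. The exceptional matroid $R_{10}$ needs a separate argument, given in \S\ref{exceptional}. The pieces are assembled in \S\ref{unimodular}.

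\section{Combinatorics}

\subsection{Notations}
We write $\pi(x)=\sum_{a\in X}x_aa$ for $x\in\Z^X$, and $\sum F$ for the sum of all values of a function $F$. A log-concave function $f$ on $\Z$ satisfies
\begin{equation}\label{weight}
f(x)f(y)\le f(m)f(m')\quad\text{if } m+m'=x+y \text{ and } |m-m'|\le|x-y|.
\end{equation}
By truncation and monotone convergence, it is enough to prove our results for finitely supported weights. We assume this until the end of \S\ref{unimodular}.

\begin{definition}
The pair $(X,\delta)$ is \emph{good} if \eqref{ineq} holds for all systems of weights and all $b,b',\beta\in\Gamma$ with $b+b'=2\beta+\delta$.
\end{definition}

This property is not affected by changing the sign of $\delta$ or of vectors of $X$. If $[X,\delta]$ is unimodular, it generates a direct summand of $\Gamma$. The left side of \eqref{ineq} vanishes unless $b,b'$, and hence $\beta$, lie in this summand. So we may assume, when convenient, that $[X,\delta]$ generates $\Gamma$.

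\subsection{Boxes}
For $c\in\Z_{\ge0}^X$ and $B\in\Gamma$ set
\[
N_c(B)=\#\{n\in\Z^X:\ |n_a|\le c_a,\ \ n_a\equiv c_a \bmod 2,\ \ \pi(n)=B\}.
\]
The function $N_c$ is even and is supported on $\pi(c)+2\Gamma$. If the weights are the characteristic functions of the intervals $[0,c_a]$, the substitution $n=2x-c$ gives
\begin{equation}\label{NP}
\PP_X(b)=N_c\big(2b-\pi(c)\big).
\end{equation}

\begin{lemma}\label{box}
The pair $(X,\delta)$ is good if and only if $N_c(B)\le N_c(\delta)$ for all $B$ and all $c$ with $\pi(c)\equiv\delta \bmod 2\Gamma$. In this case \eqref{ineq} holds coefficient by coefficient.
\end{lemma}

\begin{proof}
Suppose that the pair is good, and let $B\equiv\delta$. Apply \eqref{ineq} to \eqref{NP}, with $b,b'=(\pi(c)\pm B)/2$. We get $N_c(B)^2\le N_c(\delta)^2$.

For the converse, write a pair $(x,y)$ in terms of $s=x+y$ and $n=x-y$. The coefficient of $z^s$ in $\PP_X(b)\PP_X(b')$ is zero unless $\pi(s)=b+b'$, and then it equals
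\[
\sum_{n\equiv s,\ \pi(n)=b-b'}\ \prod_a f_a\Big(\frac{s_a+n_a}2\Big)f_a\Big(\frac{s_a-n_a}2\Big).
\]
By \eqref{weight}, the factor indexed by $a$ is an even function of $n_a$, non-increasing in $|n_a|$. It is therefore a non-negative combination of characteristic functions of intervals $|n_a|\le c_a$ with $c_a\equiv s_a$. So our coefficient has the form $\sum_c\lambda_cN_c(b-b')$, where the $\lambda_c\ge0$ depend only on $s$ and the weights, and $\pi(c)\equiv\pi(s)\equiv\delta$. The same coefficient on the right side of \eqref{ineq} is $\sum_c\lambda_cN_c(\delta)$.
\end{proof}

\subsection{Rounding}
Call $\psi:\Z\to\Z$ a \emph{rounding function} if $\psi(n)\equiv n\bmod 2$ and $|\psi(n+1)-\psi(n)|=1$ for all $n$. The basic example takes two consecutive values, according to the parity of $n$. Given $x,y\in\Z$, we define integers $m,m'$ by
\[
m+m'=x+y,\qquad m-m'=\psi(x-y).
\]
The next lemma is proved in \cite{KL} for the basic example and in \cite{HKS} in general. We include a proof by monotone coupling, an approach introduced for these inequalities in \cite{GRST}.

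\begin{lemma}\label{line}
Let $F,G,H,K:\Z\to\mathbb R_{\ge0}$ be finitely supported. If $F(x)G(y)\le H(m)K(m')$ for all $x,y$, then $\sum F\sum G\le\sum H\sum K$.
\end{lemma}

\begin{proof}
We may assume $F,G\ne0$. Let $x,y$ be random integers with laws proportional to $F,G$, both non-decreasing functions of the same uniform variable. The pair $(x,y)$ lives on a \emph{staircase}, that is a finite sequence of points of $\Z^2$ in which each step increases one coordinate by $1$. Let $\ell_s\ge0$ be the probability of the $s$-th point.

Keep the $\ell_s$ fixed, and attach to any staircase of the same length the sum $\mathcal E$ of the entropies of its two coordinates. This number depends only on the set of times at which the staircase turns. We claim that adding a turn does not decrease $\mathcal E$.

Suppose that the two steps adjacent to time $s$ both increase the first coordinate. Then the value of the first coordinate at time $s$ has probability $\ell_s$. The value of the second has probability $p+\ell_s+q$, where $p$ and $q$ come from earlier and later times. To add a turn at $s$, we exchange the two kinds of steps after time $s$. This replaces the two probabilities by $\ell_s+q$ and $p+\ell_s$, and only permutes the others. The claim follows from the concavity of $-t\log t$.

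The points $(m,m')$ form a staircase too. A turn at time $s$ means that $x-y$ has the same value at times $s-1$ and $s+1$, and then so does $m-m'$. By the claim, $\mathcal E(x,y)\le\mathcal E(m,m')$. Therefore
\begin{align*}
\log\textstyle\sum F+\log\sum G&=\mathbb E\log\big(F(x)G(y)\big)+\mathcal E(x,y)\\
&\le\mathbb E\log\big(H(m)K(m')\big)+\mathcal E(m,m')\le\log\textstyle\sum H+\log\sum K,
\end{align*}
the last step being Jensen's inequality.
\end{proof}

A \emph{rounding rule} on $\Z^r$ is a map $n\mapsto d$ defined recursively as follows. Choose a basis of $\Z^r$ and a rounding function $\psi$, and set $d_1=\psi(n_1)$. Then apply to the other coordinates a rounding rule on $\Z^{r-1}$, which may depend on $n_1$.

\begin{corollary}\label{rule}
Lemma \ref{line} holds on $\Z^r$ when $m+m'=x+y$ and $m-m'$ is the image of $x-y$ under a rounding rule.
\end{corollary}

\begin{proof}
Let $F_1,G_1,H_1,K_1$ be the sums of the four functions over the last $r-1$ coordinates. For fixed $x_1,y_1$, induction on $r$ gives $F_1(x_1)G_1(y_1)\le H_1(m_1)K_1(m'_1)$. Now apply Lemma \ref{line}.
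\end{proof}

\subsection{Removing a vector}

\begin{lemma}\label{remove}
Let $X=[Y,a]$. If $(Y,\delta)$ and $(Y,\delta-a)$ are good, then $(X,\delta)$ is good.
\end{lemma}

\begin{proof}
Apply Lemma \ref{line}, with $m-m'\in\{0,1\}$, to
\begin{align*}
F(x)&=f_a(x)\,\PP_Y(b-xa),& H(m)&=f_a(m)\,\PP_Y(\beta+\delta-ma),\\
G(y)&=f_a(y)\,\PP_Y(b'-ya),& K(m')&=f_a(m')\,\PP_Y(\beta-m'a).
\end{align*}
The arguments of $\PP_Y$ in $H$ and $K$ differ by $\delta$ or by $\delta-a$. So the hypothesis of that lemma follows from \eqref{weight} and from the goodness of the two pairs.
\end{proof}

\begin{corollary}\label{parallel}
If $(Y,0)$ and $(Y,t)$ are good, then $([Y,t],0)$ and $([Y,t],t)$ are good. Moreover each sequence $j\mapsto\PP_Y(b+jt)$ is log-concave, hence unimodal.
\end{corollary}

\begin{proof}
The first assertion is Lemma \ref{remove}. The sequence $g(j)=\PP_Y(b+jt)$ satisfies $g(i)g(j)\le g(\lfloor\frac{i+j}2\rfloor)\,g(\lceil\frac{i+j}2\rceil)$, so it has no internal zeros and is log-concave.
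\end{proof}

\section{Graphs}\label{graphs}

Let $Q$ be a finite oriented graph with vertex set $V$ and edge set $E$; loops and multiple edges are allowed. Let $(\epsilon_u)$ be the basis of $\Z^V$. The boundary map $\partial:\Z^E\to\Z^V$ sends an edge from $u$ to $u'$ to $\epsilon_u-\epsilon_{u'}$. We prove a Pr\'ekopa--Leindler inequality on its fibers.

\begin{theorem}\label{flows}
Let $\delta=\epsilon_u-\epsilon_v$, where $u,v\in V$ may be equal, and let $b+b'=2\beta+\delta$ in $\Z^V$. Let $F,G,H,K$ be finitely supported non-negative functions on the fibers of $\partial$ over $b$, $b'$, $\beta+\delta$, $\beta$ respectively. Assume that
\[
F(x)G(y)\le H(m)K(m')
\]
whenever $m+m'=x+y$ and $|m_e-m'_e|\le1$ for all $e\in E$. Then $\sum F\sum G\le\sum H\sum K$.
\end{theorem}

\begin{proof}
We use induction on $|E|$, and we may assume that the fibers over $b$ and $b'$ are not empty. If $E$ is empty, then $b=b'=0$. This forces $\delta=\beta=0$, and the conclusion is the hypothesis.

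Let $E$ be non-empty. We claim that we may assume that some edge $e$ has $u$ as an endpoint. If $u=v$, then $\delta=0$ and we are free to rename $u=v$. If $u\ne v$, then $b_u+b'_u$ is odd. So one of $b_u,b'_u$ is non-zero, and $u$ is not isolated.

Reversing $e$ if necessary, we suppose that it goes from $u$ to a vertex $u'$, and we set $a=\epsilon_u-\epsilon_{u'}$. Let $F_1,G_1,H_1,K_1$ be the functions on $\Z$ obtained by summing $F,G,H,K$ over the vectors with a given coordinate on $e$.

Fix $x_e,y_e\in\Z$, and define $m_e,m'_e$ by $m_e+m_e'=x_e+y_e$ and $m_e-m'_e\in\{0,1\}$. With these four coordinates fixed, $F,G,H,K$ become functions on fibers of the boundary map of $Q\setminus e$, namely those over
\[
b-x_ea,\qquad b'-y_ea,\qquad \beta+\delta-m_ea,\qquad \beta-m'_ea .
\]
The first two vectors have the same sum as the last two. The difference of the last two is $\epsilon_u-\epsilon_v$ if $m_e=m'_e$, and $\epsilon_{u'}-\epsilon_v$ otherwise. In both cases the induction hypothesis applies, and gives
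\[
F_1(x_e)G_1(y_e)\le H_1(m_e)K_1(m'_e).
\]
We conclude by Lemma \ref{line}.
\end{proof}

Take for all four functions the product of the weights, and use \eqref{weight}.

\begin{corollary}\label{graphic}
If $X$ is the list of the boundaries of the edges of a graph, the pair $(X,\epsilon_u-\epsilon_v)$ is good for all vertices $u,v$.
\end{corollary}

Contingency tables are the non-negative flows on a complete bipartite graph, oriented from rows to columns. So the case $u=v$ proves Corollary \ref{tables}.

\section{The exceptional list}\label{exceptional}

In this section $\Gamma$ is the lattice of margins of $3\times3$ integer matrices, that is of the pairs in $\Z^3\times\Z^3$ whose two members have the same sum. The list $X$ consists of the margins $(\epsilon_i;\epsilon_j)$ of the nine matrix units, and $\one=(1,1,1;1,1,1)$. The list $[X,\one]$ is unimodular, and it represents the matroid $R_{10}$ (cf.\ \cite{Ox}).

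We call \emph{root} a vector of $\Gamma$ with exactly two non-zero entries, both equal to $\pm1$. By Corollary \ref{graphic} for the graph $K_{3,3}$, the pair $(X,\alpha)$ is good when $\alpha$ is a root or zero. We must prove that $(X,\one)$ is good. We begin with a special case, where the rounding depends on the values of the coordinates and not only on their parity.

\begin{lemma}\label{special}
Let $b+b'=2\beta+\one$. Suppose that $B=b-b'$ has at least two positive row sums and at least two positive column sums. Then \eqref{ineq} holds with $\delta=\one$.
\end{lemma}

\begin{proof}
We may assume that the positive sums occur in the first two rows and the first two columns. A matrix with given margins is determined by its upper left $2\times2$ block, which is arbitrary. This identifies each fiber of $\pi$ with $\Z^4$.

Let $n$ be a matrix with margins $B$. Denote by $\rho_1,\rho_2$ the row sums of its block, by $\kappa_1,\kappa_2$ the column sums, and by $\tau$ the total. We shall give a rounding rule on blocks. We complete the rounded block to a matrix $d$ with margins $\one$, and mark by a bar the sums of the block of $d$. Thus
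\[
d_{i3}=1-\bar\rho_i,\qquad d_{3j}=1-\bar\kappa_j,\qquad d_{33}=\bar\tau-1\qquad(i,j\le2).
\]
All entries of $B$ are odd, so $d\equiv n\bmod 2$.

By \eqref{weight} and Corollary \ref{rule}, it is enough to achieve $|d_{ij}|\le|n_{ij}|$ for all nine entries. This is automatic where $|d_{ij}|\le1$. Where $|d_{ij}|=2$ it means that $n_{ij}\neq0$. Every rounding function below is constant on one parity class, and takes values adjacent to this constant on the other.

We round $\tau$ first. Set $\bar\tau=1$ if $\tau$ is odd, $\bar\tau=0$ if $\tau=0$, and $\bar\tau=2$ otherwise. In all cases $|d_{33}|\le1$.

\smallskip
i) \emph{$\tau$ is odd.} Round $\rho_1$ and then $\kappa_1$ into $\{0,1\}$. The block of $d$ now has the margins of a matrix unit. Two blocks with these margins have entries in $\{0,\pm1\}$, and their upper left entries are consecutive. We round $n_{11}$ to one of these two values.

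\smallskip
ii) \emph{$\tau$ is even and non-zero.} If $\rho_1$ is odd, set $\bar\rho_1=\bar\rho_2=1$. Then round $n_{11}$ and $n_{21}$ into $\{0,1\}$.

If $\rho_1$ is even, set $(\bar\rho_1,\bar\rho_2)=(2,0)$ or $(0,2)$, placing the $2$ on a row with $\rho_i\ne0$. Next round that row of the block. It becomes $(1,1)$ if its entries are odd. Otherwise it becomes $(2,0)$ or $(0,2)$, with the $2$ placed on a non-zero entry. Finally round the other row to $(0,0)$ or $\pm(1,-1)$, with the sign chosen so that $0\le\bar\kappa_j\le2$.

In both cases all $\bar\rho_i$ and $\bar\kappa_j$ lie in $\{0,1,2\}$, so the entries of $d$ outside the block lie in $\{0,\pm1\}$.

\smallskip
iii) \emph{$\tau=0$.} Round $\rho_1$ to $0$ if it is even, and to its sign if it is odd. Then do the same for $\kappa_1$. If $d_{i3}=2$, then $\rho_i<0$. Since the $i$-th row sum of $n$ is positive, we get $n_{i3}>0$, as required. The columns are treated in the same way.

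If $\bar\rho_1$ or $\bar\kappa_1$ is zero, there are two blocks with the prescribed margins, with entries in $\{0,\pm1\}$ and consecutive upper left entries. We finish as in i). Otherwise we may assume, after exchanging rows or columns, that $\rho_1,\kappa_1>0$. We take the block
\[
\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\begin{pmatrix}2&-1\\-1&0\end{pmatrix}\qquad\text{or}\qquad
\begin{pmatrix}0&1\\1&-2\end{pmatrix}
\]
according as $n_{11}$ is odd, even and non-zero, or zero. In the last case $n_{22}=-\rho_1-\kappa_1\ne0$.
\end{proof}

The general case follows by a descent.

\begin{proposition}\label{R10}
The pair $(X,\one)$ is good.
\end{proposition}

\begin{proof}
We use Lemma \ref{box}. Fix $c$ with $\pi(c)\equiv\one$, and write $N=N_c$. This function is supported on the vectors whose six entries are odd.

We first check that $N(\one)>0$. The positions where $c$ is odd form a subgraph of $K_{3,3}$ with all degrees odd. Such a subgraph is a perfect matching, or the union of a row and a column, or the whole graph. In each case we can put signs on its edges so that the margins are $\one$. In the first case we take no minus sign, in the second one on the common entry of the row and the column, and in the third on the diagonal.

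Suppose that $N(B)>N(\one)$ for some $B$, and choose such a $B$ with the least $\ell^1$ norm. The vector $(B-\one)/2$ lies in $\Gamma$, so it has an even number of odd entries. Hence an even number of entries of $B$ are congruent to $3$ modulo $4$. Replacing $B$ by $-B$ if necessary, we assume that this number is $0$ or $2$.

Set $C=(B+\one)/2$. Let $\alpha$ be zero in the first case, and in the second case a root supported on the two even entries of $C$. The vectors $C\pm\alpha$ have odd entries. Since $(X,\alpha)$ is good, \eqref{NP} gives
\[
N(B)\,N(\one)\le N(C+\alpha)\,N(C-\alpha).
\]
Hence one of $N(C\pm\alpha)$ is larger than $N(\one)$.

An entry $k\equiv1\bmod4$ of $B$ is replaced in $C\pm\alpha$ by $(k+1)/2$. An entry $k\equiv3$ is replaced by $(k+3)/2$ or $(k-1)/2$. The absolute value never increases, and it decreases strictly unless $k\in\{1,-1,3\}$. By minimality, all entries of $B$ lie in $\{1,-1,3\}$.

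It follows that $(B-\one)/2$ is zero or a root. So $B$ has at most one negative row sum and at most one negative column sum. Lemma \ref{special} and \eqref{NP} now give $N(B)^2\le N(\one)^2$, a contradiction.
\end{proof}

\section{Unimodular lists}\label{unimodular}

\subsection{Decompositions}\label{decomp}
The matroids of unimodular lists are the regular matroids. We recall the facts that we need; see \cite{Ox} and \cite[Ch.~19]{Sbook}.

$\bullet$ A unimodular list which generates $\Gamma$ is determined by its matroid, up to isomorphism and changes of sign.

$\bullet$ Suppose that the matroid is connected but not $3$-connected. Then the list splits into two parts, with at least two elements each, which generate lattices $\Gamma_1,\Gamma_2$ with $\Gamma_1\cap\Gamma_2=\Z t$, $t\neq0$. Each part remains unimodular when we add $t$ to it.

$\bullet$ A \emph{triangle} in a unimodular list is a triple of vectors spanning a plane, with $\pm t_1\pm t_2\pm t_3=0$. The $3$-sum of two regular matroids along a triangle is regular. It is represented by gluing the two lattices along the planes generated by the triangles, and then deleting the triangles. By convention each summand has at least seven elements.

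$\bullet$ The automorphism group of $R_{10}$ is transitive on its elements.

We use Seymour's theorem \cite{Se} in the form given by Aprile and Fiorini \cite{AF}.

\begin{theorem}\label{seymour}
Let $M$ be a $3$-connected regular matroid different from $R_{10}$. There is a tree, whose nodes are graphic or cographic matroids, such that $M$ is obtained by performing the $3$-sums attached to the edges of the tree, in any order. Moreover, if a node is the cographic matroid of a graph, each triangle of this node used in a $3$-sum consists of the three edges at a trivalent vertex.
\end{theorem}

In the next two subsections $[X,\delta]$ is unimodular and generates $\Gamma$, with $\delta\ne0$, and $M$ is its matroid. We assume by induction that $(Y,\eta)$ is good whenever $[Y,\eta]$ is unimodular and $|Y|<|X|$.

\subsection{Gluing along a line}

\begin{proposition}\label{twosum}
If $M$ is connected but not $3$-connected, then $(X,\delta)$ is good.
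\end{proposition}

\begin{proof}
Split the list as in \S\ref{decomp} into $[X_1,\delta]$ and $X_2$, with $|X_1|\ge1$ and $|X_2|\ge2$. The pairs $(X_i,0)$, $(X_i,t)$ and $([X_1,t],\delta)$ are good by induction. The pairs $([X_2,t],0)$ and $([X_2,t],t)$ are good by Corollary \ref{parallel}.

We use Lemma \ref{box}. Fix $c$ with $\pi(c)\equiv\delta$. Let $c_1,c_2$ be its restrictions to $X_1,X_2$, and $N_1,N_2$ the corresponding functions. Since $\Gamma_1\cap\Gamma_2=\Z t$, there is an $\varepsilon\in\{0,1\}$ with
\[
\pi(c_1)\equiv\delta+\varepsilon t \bmod 2\Gamma_1,\qquad \pi(c_2)\equiv\varepsilon t \bmod 2\Gamma_2 .
\]
Let $B\equiv\delta$, and write $B=B_1+B_2$ with $B_1\in\delta+2\Gamma_1$ and $B_2\in2\Gamma_2$. Define four sequences on $\varepsilon+2\Z$:
\begin{align*}
W(j)&=N_1(B_1-jt),& w(j)&=N_2(B_2+jt),\\
W_0(j)&=N_1(\delta-jt),& w_0(j)&=N_2(jt).
\end{align*}
Then $N_c(B)=\sum wW$ and $N_c(\delta)=\sum w_0W_0$. The four sequences are unimodal by Corollary \ref{parallel}, and $w_0$ is even. For a sequence $g$, denote by $g^\downarrow$ its decreasing rearrangement, and by $S_\ell(g)$ the sum of its $\ell$ largest values. If $g$ is unimodal, these values occupy $\ell$ consecutive places.

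A sum of $\ell$ consecutive values of $w$ is a value of the function $N_{(c_2,\ell-1)}$ of the list $[X_2,t]$. By Lemma \ref{box}, this function attains its maximum at $0$ or at $t$, according to the parity of $\varepsilon+\ell-1$. That maximum is a sum of $\ell$ values of $w_0$. Hence
\begin{equation}\label{maj1}
S_\ell(w)\le S_\ell(w_0)\qquad\text{for all }\ell\ge1 .
\end{equation}
The same argument for the pair $([X_1,t],\delta)$ gives
\begin{equation}\label{maj2}
S_{k+1}(W)\le\sum_{|j|\le k}W_0(j)\qquad\text{for all }k\ge0,\ k\equiv\varepsilon \bmod 2 .
\end{equation}

Write $w_0=\sum_{k\equiv\varepsilon}\lambda_k\chi_k$, where $\lambda_k\ge0$ and $\chi_k$ is the characteristic function of $|j|\le k$. We use in turn the rearrangement inequality, Abel summation with \eqref{maj1}, and \eqref{maj2}:
\[
\sum wW\le\sum w^\downarrow W^\downarrow\le\sum w_0^\downarrow W^\downarrow=\sum_k\lambda_kS_{k+1}(W)\le\sum w_0W_0 .\qedhere
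\]
\end{proof}

\subsection{Gluing along planes}

\begin{proposition}\label{threesum}
If $M$ is $3$-connected and different from $R_{10}$, then $(X,\delta)$ is good.
\end{proposition}

\begin{proof}
We may assume that $M$ has at least two elements, since for empty $X$ the equation $0=2\beta+\delta$ has no solution. Take a tree as in Theorem \ref{seymour}, and let $M_0$ be the node containing $\delta$. Perform all the $3$-sums which do not involve $M_0$.

We obtain a unimodular list $[X_0,\delta,T_1,\ldots,T_r]$ representing $M_0$ in a lattice $\Gamma_0$, where the $T_j$ are disjoint triangles and $r\ge0$. We also obtain unimodular lists $[X_j,T_j]$ in lattices $\Gamma_j$, for $1\le j\le r$. The list $X$ is the union of $X_0,\ldots,X_r$, and $\Gamma$ is obtained by gluing each $\Gamma_j$ to $\Gamma_0$ along $P_j=\Z T_j$.

Since $M_0$ has at least seven elements when $r\ge1$, each $X_j$ with $j\ge1$ is shorter than $X$. So $(X_j,0)$ is good, and $(X_j,t)$ is good for $t\in T_j$.

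Let $P=\Z^{X_0}\oplus\bigoplus_{j\ge1}P_j$, and let $\pi_0:P\to\Gamma_0$ be the sum map. Call an element of $P$ \emph{small} if its coordinates in $\Z^{X_0}$ lie in $\{0,\pm1\}$, and its component in each $P_j$ is zero or $\pm t$ with $t\in T_j$.

Let $b+b'=2\beta+\delta$. Write $b=\sum_{j\ge0}b_j$ and $\beta=\sum_{j\ge0}\beta_j$ with $b_j,\beta_j\in\Gamma_j$. Then $b'=\sum b'_j$, where
\[
b_0+b'_0=2\beta_0+\delta,\qquad b_j+b'_j=2\beta_j\quad(j\ge1).
\]
On the fiber $\pi_0^{-1}(b_0)$ define
\[
F\big((x_a),(p_j)\big)=\prod_{a\in X_0}f_a(x_a)\prod_{j\ge1}\PP_{X_j}(b_j+p_j).
\]
Then $\sum F=\PP_X(b)$. Define $G$ in the same way on the fiber over $b'_0$, using the $b'_j$. Define $H$ and $K$ on the fibers over $\beta_0+\delta$ and $\beta_0$, using the $\beta_j$ in both cases. By \eqref{weight} and the goodness of the pairs above,
\begin{equation}\label{small}
F(x)G(y)\le H(m)K(m')\quad\text{if } m+m'=x+y \text{ and } m-m' \text{ is small.}
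\end{equation}
It remains to deduce that $\sum F\sum G\le\sum H\sum K$.

\smallskip
i) \emph{$M_0$ is graphic.} Then $\delta$ is an edge and each $T_j$ is a triangle of a graph. Delete $\delta$, and replace each $T_j$ by a new vertex joined to the three vertices of $T_j$. The boundary map identifies $P_j$ with the group of flows on these three new edges which have zero boundary at the new vertex. Such a flow with values in $\{0,\pm1\}$ corresponds to $0$ or to $\pm t$ with $t\in T_j$.

Thus the fibers of $\pi_0$ are fibers of the boundary map of the new graph, and \eqref{small} is the hypothesis of Theorem \ref{flows}.

\smallskip
ii) \emph{$M_0$ is cographic.} There is a connected graph with $\Gamma_0=\Z^E/\nabla\Z^V$, where $\nabla$ is the coboundary, and the vectors of the list are the classes of the edges. Each $T_j$ is the star of a trivalent vertex $z_j$, and $P_j=\Z^{T_j}/\Z\nabla\epsilon_{z_j}$. The element $\delta$ is not a coloop. So $\pi_0$ is surjective, and the edge $\delta$ joins two distinct vertices $u,v$. These belong to $V'=V\setminus\{z_1,\ldots,z_r\}$.

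A function $h$ on $V'$ defines an element $\nabla h$ of $P$, obtained by extending $h$ arbitrarily to the $z_j$ and forgetting the coordinate on $\delta$. After labelling $u,v$ suitably, we have $\pi_0(\nabla h)=(h(u)-h(v))\,\delta$. The map $h\mapsto\nabla h$ identifies $\Z^{V'\setminus\{u,v\}}$ with the kernel of $\pi_0$.

If $h$ takes values in $\{0,1\}$, then $\nabla h$ is small. Indeed, orient the edges of $T_j$ away from $z_j$. The component of $\nabla h$ in $P_j$ is then a vector of $\{0,1\}^3$ taken modulo $(1,1,1)$.

Choose base points $x^0,y^0,m^0,m'^0$ in the four fibers, with $x^0+y^0=m^0+m'^0$. They identify each fiber with $\Z^{V'\setminus\{u,v\}}$. Write $m^0-m'^0=\nabla h^0$, with $h^0(u)=1$ and $h^0(v)=0$. Round each coordinate $z$ into $\{-h^0(z),\,1-h^0(z)\}$. For this rule $m-m'=\nabla h$ with $h$ taking values in $\{0,1\}$. We conclude by \eqref{small} and Corollary \ref{rule}.
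\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem \ref{sharp}]
By Lemma \ref{box}, it suffices to show that $(X,\delta)$ is good. We use induction on $|X|$. If $X$ is empty, the left side of \eqref{ineq} vanishes unless $b=b'=0$. Then $\delta=-2\beta$, which forces $\delta=\beta=0$ since a non-zero $\delta$ is primitive.

If $\delta=0$, write $X=[Y,a]$ and apply Corollary \ref{parallel}. So let $\delta\ne0$, and let $M$ be the matroid of $[X,\delta]$.

Suppose that $M$ is disconnected. Then $\Gamma=\Gamma_1\oplus\Gamma_2$, with $[X_1,\delta]$ in $\Gamma_1$ and a non-empty list $X_2$ in $\Gamma_2$. If $X_1$ is empty, the congruence $\pi(c)\equiv\delta$ of Lemma \ref{box} has no solution, and there is nothing to prove. Otherwise $\PP_X$ is the product of $\PP_{X_1}$ and $\PP_{X_2}$, and we apply induction to $(X_1,\delta)$ and $(X_2,0)$.

If $M=R_{10}$, the facts recalled in \S\ref{decomp} identify $(X,\delta)$ with the pair of Proposition \ref{R10}. The remaining cases are Propositions \ref{twosum} and \ref{threesum}.
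\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). Theorem \ref{sharp} with $\delta=0$ gives the inequality for three consecutive lattice points on any line. To get (2), we must check that $\PP_X$ has no internal zeros on a line.

Suppose that $\PP_X(b)\PP_X(b')>0$ and that $\beta\in\Gamma$ lies between $b$ and $b'$. Consider the polytope of the real vectors $x$ with $\pi(x)=\beta$, such that each $x_a$ lies in the convex hull of the support of $f_a$. It is not empty. At a vertex, the vectors $a$ for which $x_a$ is not an endpoint of its interval are linearly independent. By unimodularity the vertex is integral, so $\PP_X(\beta)>0$.

Clearly (2) implies (3). Finally, suppose that a linearly independent sublist $Y$ does not generate a direct summand of $\Gamma$. Its cone contains a vector $\gamma\in\Gamma$ which is not in $\Z Y$, and $k\gamma\in\Z Y$ for some $k>1$. Then $\PP_Y(0)=\PP_Y(k\gamma)=1$ and $\PP_Y(\gamma)=0$, which contradicts (3).
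\end{proof}

\section{Back to multiplicities}

\subsection{Consequences}
Let $G$ be a torus with character group $\Gamma$, and let $X$ be a list of non-zero characters spanning $\Gamma\otimes\mathbb R$. As in \cite{DPV}, let $M_X^f\subset M_X$ be the set of points with finite stabilizer. The stabilizer of a point with support $Y$ is dual to $\Gamma/\Z Y$. So $G$ acts freely on $M_X^f$ exactly when $X$ is unimodular.

Each chamber $\mathfrak c$ of the arrangement defined by a sublist $Y$ gives an Atiyah--Singer symbol on $M_Y$. Up to sign and translation, its index multiplicity is the partition function of the list obtained from $Y$ by changing signs so that all vectors are positive on $\mathfrak c$ (see \cite{DPV}). Theorem \ref{main} thus has the following form.

\begin{corollary}
The torus $G$ acts freely on $M_X^f$ if and only if, for every sublist $Y$ and every Atiyah--Singer symbol on $M_Y$, the absolute value of the index multiplicity is log-concave.
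\end{corollary}

The last assertion of Theorem \ref{sharp} lifts the inequality to representations. Denote by $S_b$ the $b$-weight space of $S(M_X)$.

\begin{corollary}
Let $X$ be unimodular and span a pointed cone, and let $b+b'=2\beta$. As a representation of $(S^1)^X$, the space $S_b\otimes S_{b'}$ embeds in $S_\beta\otimes S_\beta$.
\end{corollary}

We record three more special cases of Theorem \ref{main}.

\begin{corollary}
\begin{enumerate}
\item The weight multiplicities of a Verma module of $\mathfrak{sl}_n$ are log-concave along every line.
\item Let $\Pi=\{x:Ax\le b\}$ be a non-empty polytope, with $A$ totally unimodular and $b$ integral. The number of integral points in $k\Pi$ is a log-concave function of $k\ge0$.
\item The number of $k$-regular spanning subgraphs of a bipartite graph is a log-concave function of $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take the positive roots $\epsilon_i-\epsilon_j$. For (2), take the columns of $(A\,|\,I)$, with the weight $1$ on the columns of $A$ and the characteristic function of $\Z_{\ge0}$ on the others. For (3), take the edges of the graph with capacities $1$.
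\end{proof}

\subsection{Limits of the inequality}\label{limits}
One might hope that any two margins can be replaced by two margins with the same sum, differing by at most $1$ in each entry, without decreasing the product. This is false, so the hypothesis on $\delta$ in Theorem \ref{sharp} cannot be dropped.

\begin{example}
We have $T(1,1,2;1,1,2)\,T(0,0,0;0,0,0)=7$. Up to symmetry there are two decompositions of $(1,1,2;1,1,2)$ of this kind. They give
\[
T(1,1,1;1,1,1)\,T(0,0,1;0,0,1)=6,\qquad T(1,0,1;1,0,1)\,T(0,1,1;0,1,1)=4 .
\]
\end{example}

To treat three margins by the induction of \S\ref{graphs}, one would need the analogue of \eqref{ineq} in which the right side involves three points differing pairwise by vectors $\epsilon_u-\epsilon_v$. This is false too.

\begin{example}
Consider tables with three rows, each of sum $1$, and five columns $p,q,a_1,a_2,a_3$. The column $a_i$ may have a non-zero entry only in the $i$-th row. Write the column sums additively, and let $T$ count these tables. Then
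\[
T(a_1+a_2+a_3)\,T(2p+q)\,T(p+2q)=9>8=\prod_{i=1}^3T(p+q+a_i),
\]
although the arguments have the same sum on both sides.
\end{example}

In this example the average of the three margins is not integral. When the average $\beta$ of $b_1,\ldots,b_k$ is integral, we know neither a proof nor a counterexample for the inequality $\prod_i\PP_X(b_i)\le\PP_X(\beta)^k$ with $k\ge3$ and $X$ unimodular. Theorem \ref{main} gives it when the $b_i$ lie on a line.

\end{document}
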